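\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{MainTheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Example}[equation]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Si}{\mathfrak{S}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bi}{\boldsymbol{i}}
\newcommand{\bj}{\boldsymbol{j}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\De}{\Delta}
\newcommand{\Om}{\Omega}
\newcommand{\ut}{\underline{\theta}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
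\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\height}{ht}

\begin{document}

\title{Stratifying KLR algebras of arbitrary symmetrizable types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that KLR algebras of all symmetrizable Kac--Moody types are properly stratified, for every convex preorder and over every field. The corresponding chains of ideals exist over any commutative ring. The proof rests on an explicit finite projective resolution of the semicuspidal algebras, which also shows that these algebras are free over the integers.
\end{abstract}

\maketitle

\section{Introduction}

Khovanov--Lauda--Rouquier (KLR) algebras $R_\theta$ are defined in \cite{KL1,KL2,Ro} for every symmetrizable Kac--Moody type. A convex order on the positive roots reduces the classification of their irreducible modules to the classification of the semicuspidal ones. This is done in \cite{KR,McN} for finite types, in \cite{Kcusp} for affine types, and in \cite{TW} in general.

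The homological form of this reduction says that $R_\theta$ is properly stratified by semicuspidal algebras. In finite types it is proved in \cite{Kato,BKM}. In affine $ADE$ types it is due to McNamara \cite{McNAff} in characteristic zero, and to Kleshchev and Muth \cite{KM} in characteristic $p>\min_i n_i$, where $\theta=\sum_i n_i\al_i$. Murata \cite{Mu} has removed the bound on $p$ and covered all affine types; see also \cite{MM2} for type $A_1^{(1)}$. In an arbitrary symmetrizable type, Murata attaches a stratification to each reduced expression in the Weyl group. It splits off finitely many real roots and keeps all other roots together, including all the imaginary ones. In indefinite types the imaginary roots lie on infinitely many rays, and to our knowledge no stratification separating these rays was known.

The goal of this paper is to prove the stratification theorem for all symmetrizable types, all convex preorders, all parameters and all characteristics. The argument treats real and imaginary roots in the same way. It uses no classification of semicuspidal modules and no result special to characteristic zero.

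Sections~\ref{SStrat}--\ref{SKLR} contain the background on stratified algebras, convex preorders and KLR algebras. Section~\ref{SSemi} contains the main construction. Let $k$ be a commutative ring, let $\theta\in Q_+$ have height $n\geq1$, and let $\phi$ be a real linear functional on the root lattice with $\phi(\theta)\leq 0$. For a word $\bi\in I^\theta$ and a permutation $w\in\Si_n$, put
\begin{align*}
B(\bi)&:=\{1\leq s<n\mid \phi(\al_{i_1}+\dots+\al_{i_s})>0\},\\
\Des(w)&:=\{1\leq s<n\mid w^{-1}(s)>w^{-1}(s+1)\}.
\end{align*}
Let $C^\phi_\theta$ be the quotient of $R_\theta$ by the ideal generated by all $1_{\bi}$ with $B(\bi)\neq\varnothing$. Every semicuspidal algebra is of this form. In \S\ref{SSComplex} we build a complex $X^\phi_\theta$ of $R_\theta$-bimodules from parabolic induction and restriction.

\begin{MainTheorem}\label{T1}
Let $k$ be any commutative ring.
\begin{enumerate}
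\item[(i)] The complex $X^\phi_\theta$ is a resolution of $C^\phi_\theta$ of length at most $n-1$. Its terms are finitely generated and projective on each side.
\item[(ii)] For $\bj\in I^\theta$, the $R_\theta$-module $C^\phi_\theta1_{\bj}$ has a projective resolution with $m$th term
$$\bigoplus_{w}q^{\deg\psi_w1_{\bj}}R_\theta1_{w\bj},$$
summed over all $w\in\Si_n$ with $\Des(w)=B(w\bj)$ and $|\Des(w)|=m$.
\item[(iii)] Each graded component of $1_{\bi}C^\phi_\theta1_{\bj}$ is a finitely generated projective $k$-module. Its rank is independent of $k$ and of the parameters of $R_\theta$.
\end{enumerate}
\end{MainTheorem}

In Section~\ref{SStratKLR} we fix a convex preorder. It determines a partially ordered set $\Xi(\theta)$ of Kostant partitions. To $\xi\in\Xi(\theta)$ correspond a parabolic subalgebra $R_\xi$ with unit $1_\xi$ and its semicuspidal quotient $C_\xi$. For an upper subset $\Om\subseteq\Xi(\theta)$, let $J_\Om$ be the ideal of $R_\theta$ generated by the $1_\xi$ with $\xi\in\Om$.

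\begin{MainTheorem}\label{T2}
Let $k$ be any commutative ring. Then $J_{\Xi(\theta)}=R_\theta$. If $\xi$ is a minimal element of an upper subset $\Om$, then multiplication induces an isomorphism of bimodules
$$R_\theta1_\xi\otimes_{R_\xi}C_\xi\otimes_{R_\xi}1_\xi R_\theta\stackrel{\sim}{\longrightarrow}J_\Om/J_{\Om\setminus\{\xi\}}.$$
\end{MainTheorem}

\begin{MainTheorem}\label{T3}
Let $k$ be any field. For every symmetrizable type, every convex preorder and every $\theta\in Q_+$, the algebra $R_\theta$ is properly stratified. The standard (resp.\ proper standard) modules are induced from the indecomposable projective (resp.\ irreducible) $C_\xi$-modules, $\xi\in\Xi(\theta)$. A standard module induced from $C_\xi$ has projective dimension at most $\height(\theta)-l(\xi)$, where $l(\xi)$ is the number of non-zero parts of $\xi$.
\end{MainTheorem}

Section~\ref{SRed} treats reduction modulo $p$. Theorem~\ref{T1}(iii) gives the freeness of the integral imaginary semicuspidal algebras conjectured in \cite[\S7.2]{KM}, together with its analogue in all types. We do not claim priority for the affine case, which should also follow from \cite{Mu} by counting dimensions; for type $A_1^{(1)}$ compare \cite{MM1}. We do not give a presentation of the strata in indefinite types, but Proposition~\ref{PBounded} extends the boundedness theorem of \cite{McNAff} to them.

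The complex $X^\phi_\theta$ is a truncation of the Alvis--Curtis duality complex, as in \cite{DL} and, for Hecke algebras, \cite{KatoH}. Its Euler characteristic has the shape of Reineke's solution \cite{Re} of the Harder--Narasimhan recursion. We prove its exactness by combining the intertwiners of \cite{KKK} with the acyclicity lemma of Peskine and Szpiro \cite{PS}. Explicit resolutions of standard modules in finite type $A$ appear in \cite{BKM,BKS}, and \cite{Mu} contains exact sequences approximating a resolution of certain quotients of $R_\theta$.

\section{Stratification}\label{SStrat}

Algebras and modules are $\Z$-graded unless we say otherwise. The degree shift is denoted $q$, with $(qV)_m=V_{m-1}$, and $\dim_q$ is the graded dimension or rank. Complexes are indexed homologically.

\subsection{Standard modules}
We use the framework of \cite{Kdonkin} and \cite[\S2]{KM}. Let $H$ be a Noetherian algebra over a field $k$. Assume that $H$ is {\em Laurentian} (its components are finite dimensional and vanish in sufficiently negative degrees) and {\em Schurian} (irreducible modules have endomorphism algebra $k$). Let $\{L(\pi)\mid\pi\in\Pi\}$ be the irreducible modules up to isomorphism and shift, with projective covers $P(\pi)$. We call $L(\pi)$ a composition factor of $V$ if $[V:L(\pi)]_q:=\dim_q\Hom_H(P(\pi),V)$ is non-zero.

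Fix a map $\rho$ from $\Pi$ to a partially ordered set. Write $\si\leq\pi$ if $\rho(\si)\leq\rho(\pi)$, and $\si<\pi$ if $\rho(\si)<\rho(\pi)$. The {\em standard module} $\De(\pi)=P(\pi)/K(\pi)$ is the largest quotient of $P(\pi)$ whose composition factors $L(\si)$ all satisfy $\si\leq\pi$. The {\em proper standard module} $\bar\De(\pi)$ is the largest quotient of $P(\pi)$ whose radical has only composition factors $L(\si)$ with $\si<\pi$. For $\xi$ in the image of $\rho$, put $\De(\xi):=\bigoplus_{\rho(\pi)=\xi}\De(\pi)$ and $B_\xi:=\End_H(\De(\xi))^{\rm op}$.

\begin{Definition}
The algebra $H$ is {\em properly stratified} if:
\begin{enumerate}
\item[{\tt (Filt)}] each $K(\pi)$ has a finite filtration by shifts of modules $\De(\si)$ with $\si>\pi$;
\item[{\tt (Flat)}] each $\De(\xi)$ is finitely generated and flat over $B_\xi$.
\end{enumerate}
\end{Definition}

\subsection{Two lemmas on complexes}
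In both lemmas gradings are ignored, and $F$ is a bounded complex concentrated in non-negative degrees.

\begin{Lemma}\label{LAcyc}
Let $A$ be a polynomial ring in finitely many variables over a field, and let $F$ consist of finitely generated free $A$-modules. Suppose that for every prime $\pp\subset A$, with residue field $\kappa(\pp)$, we have $H_m(F\otimes_A\kappa(\pp))=0$ for $m>\height\pp$. Then $H_m(F)=0$ for $m>0$.
\end{Lemma}
\begin{proof}
The acyclicity lemma (\cite{PS}, \cite[Lemma 20.11]{Ei}) says the following. Over a Noetherian local ring of depth $d$, if a complex $0\to G_d\to\dots\to G_0$ of finitely generated free modules has homology of finite length in all positive degrees, then this homology is zero.

Suppose that $\pp$ is a minimal prime in the support of $\bigoplus_{m>0}H_m(F)$. The complex $F_\pp$ is homotopy equivalent to a minimal free complex $G$ over $A_\pp$, and $G_m$ has rank $\dim H_m(F\otimes_A\kappa(\pp))$. So $G_m=0$ for $m>\height\pp=\operatorname{depth}A_\pp$. The homology of $G$ in positive degrees is non-zero and of finite length, a contradiction.
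\end{proof}

\begin{Lemma}\label{LSplit}
Let $k$ be a commutative ring, and let $F$ consist of finitely generated projective $k$-modules. Suppose that $H_m(F\otimes_kk/\mm)=0$ for all $m>0$ and all maximal ideals $\mm$. Then $F$ is the direct sum of a contractible complex and a projective module in degree $0$.
\end{Lemma}
\begin{proof}
Let $m>0$ be the top degree of $F$. The map $F_m\to F_{m-1}$ is injective modulo every $\mm$. By Nakayama's lemma its dual is surjective, so the map is split injective. Split off $F_m$ with its image, and repeat.
\end{proof}

\section{Lie theoretic preliminaries}\label{SLie}

\subsection{Convex preorders}
Let $(c_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix. We have simple roots $\al_i$, the root lattice $Q$, its positive part $Q_+=\sum_i\Z_{\geq0}\al_i$, and the set $\Phi_+$ of positive roots. Fix a symmetric form on $Q$ with $(\al_i,\al_i)\in2\Z_{>0}$ and $c_{ij}=2(\al_i,\al_j)/(\al_i,\al_i)$. Let $\mathfrak n$ be the positive part of the Kac--Moody algebra. It is presented by generators $e_i$ and the Serre relations \cite[Theorem 9.11]{Kac}. By a {\em functional} we mean an additive map $Q\to\mathbb R$.

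\begin{Definition}\label{DConvex}
A total preorder $\preceq$ on $\Phi_+$ is {\em convex} if for every equivalence class $\cc$ and every finite $\Gamma\subseteq\Phi_+$ there is a functional $\phi$ such that, for $\be\in\Gamma$, the value $\phi(\be)$ is positive, zero or negative according as $\be\succ\cc$, $\be\in\cc$ or $\be\prec\cc$. We say that $\phi$ is {\em adapted to $\cc$ on $\Gamma$}.
\end{Definition}

This is the characterization by hyperplanes of the convex preorders of Tingley and Webster \cite[\S1.2]{TW}. For example, one may compare roots by the slope $f(\be)/\height(\be)$ for any functional $f$. We do not assume that $\preceq$ comes from a slope, or that equivalent roots are proportional.

The convex preorders of affine $ADE$ type in \cite{McNAff,KM} satisfy Definition~\ref{DConvex}. Indeed, there a class $\cc$ consists of multiples of one root $\al$. By \cite[Theorem 3.2]{McNAff}, two sets of roots, one lying strictly below the other, span cones which meet only in $0$. So there are two functionals with the required signs on $\Gamma\setminus\cc$, one positive on $\al$ and one negative on $\al$. A positive combination of them vanishes on $\al$.

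\subsection{Kostant partitions}\label{SSKostant}
Fix a convex preorder and $\theta\in Q_+$. Put $\Gamma_\theta:=\{\be\in\Phi_+\mid\theta-\be\in Q_+\}$, and let $\cc_1\succ\dots\succ\cc_h$ be the equivalence classes in the finite set $\Gamma_\theta$. Choose functionals $\phi_a$ adapted to $\cc_a$ on $\Gamma_\theta$.

A {\em Kostant partition} of $\theta$ is a tuple $\xi=(\xi_1,\dots,\xi_h)$ with sum $\theta$, in which each $\xi_a$ is a possibly empty sum of roots from $\cc_a$. The finite set of Kostant partitions is denoted $\Xi(\theta)$. For distinct $\zeta,\xi\in\Xi(\theta)$, write $\zeta<\xi$ if $\xi_a-\zeta_a\in Q_+$ both for the first and for the last index $a$ with $\xi_a\neq\zeta_a$. This is a partial order. In the setting of \cite{KM} it is the bilexicographic order. A subset $\Om\subseteq\Xi(\theta)$ is {\em upper} if $\xi\in\Om$ and $\zeta\geq\xi$ imply $\zeta\in\Om$.

\section{KLR algebras}\label{SKLR}

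\subsection{Presentation}
Let $k$ be a commutative ring. Put $Q_{ii}:=0$. For $i\neq j$ choose {\em parameters} $Q_{ij}(u,v)=Q_{ji}(v,u)\in k[u,v]$. We require $Q_{ij}$ to be homogeneous of degree $-2(\al_i,\al_j)$ when $\deg u=(\al_i,\al_i)$ and $\deg v=(\al_j,\al_j)$, and we require the coefficient of $u^{-c_{ij}}$ to be a unit. In particular, the leading coefficient of $Q_{ij}$ as a polynomial in either variable is a unit of $k$.

Let $\theta\in Q_+$ have height $n$, and let $I^\theta$ be the set of words $\bi=i_1\cdots i_n$ with $\sum_r\al_{i_r}=\theta$. The group $\Si_n$, with simple transpositions $s_r$, acts on $I^\theta$ by $(w\bi)_r=i_{w^{-1}(r)}$. The algebra $R_\theta$ is generated by orthogonal idempotents $1_{\bi}$ $(\bi\in I^\theta)$ with sum $1$, elements $y_1,\dots,y_n$ commuting with each other and with the $1_{\bi}$, and elements $\psi_1,\dots,\psi_{n-1}$, subject to
\begin{gather*}
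\psi_r1_{\bi}=1_{s_r\bi}\psi_r,\qquad \psi_r\psi_t=\psi_t\psi_r\quad(|r-t|>1),\qquad
\psi_r^21_{\bi}=Q_{i_r,i_{r+1}}(y_r,y_{r+1})1_{\bi},\\
(y_t\psi_r-\psi_ry_{s_r(t)})1_{\bi}=\de_{i_r,i_{r+1}}(\de_{t,r+1}-\de_{t,r})1_{\bi},\\
(\psi_{r+1}\psi_r\psi_{r+1}-\psi_r\psi_{r+1}\psi_r)1_{\bi}
=\de_{i_r,i_{r+2}}\frac{Q_{i_r,i_{r+1}}(y_{r+2},y_{r+1})-Q_{i_r,i_{r+1}}(y_r,y_{r+1})}{y_{r+2}-y_r}1_{\bi}.
\end{gather*}
It is graded by $\deg y_r1_{\bi}=(\al_{i_r},\al_{i_r})$ and $\deg\psi_r1_{\bi}=-(\al_{i_r},\al_{i_{r+1}})$. Let $\tau$ be the anti-automorphism fixing the generators.

We use the following facts from \cite{KL1,KL2,Ro}. Define $\psi_w$ using a reduced expression of $w$. The elements $\psi_wy_1^{m_1}\cdots y_n^{m_n}1_{\bi}$ form a $k$-basis of $R_\theta$. Modulo the span of the basis elements with shorter permutations, $\psi_w$ is independent of the reduced expression and $y_r\psi_w=\psi_wy_{w^{-1}(r)}$. If $k$ is a field, then $R_\theta$ is Noetherian, Laurentian and Schurian. In this case its center is $(\bigoplus_{\bi}k[y_1,\dots,y_n]1_{\bi})^{\Si_n}$, a polynomial ring in $n$ variables over which $R_\theta$ is free of finite rank.

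\subsection{Induction and restriction}
For a tuple $\ut=(\theta_1,\dots,\theta_m)$ with sum $\theta$, we have the parabolic subalgebra $R_{\ut}=R_{\theta_1}\otimes\dots\otimes R_{\theta_m}$ of $R_\theta$, with unit $1_{\ut}$. Put
$$\Res_{\ut}M:=1_{\ut}M,\qquad \Ind_{\ut}N:=R_\theta1_{\ut}\otimes_{R_{\ut}}N,$$
and $M_1\circ\dots\circ M_m:=\Ind_{\ut}(M_1\boxtimes\dots\boxtimes M_m)$. The right $R_{\ut}$-module $R_\theta1_{\ut}$ is free on the $\psi_w1_{\ut}$, where $w$ runs over the {\em shuffles}, that is, the permutations which are increasing on each of the $m$ blocks. Thus
\begin{equation}\label{EShuffle}
\Ind_{\ut}N=\bigoplus_{w\ \text{shuffle}}\ \bigoplus_{\bi}\ \psi_w\otimes1_{\bi}N,\qquad \psi_w\otimes1_{\bi}N\subseteq1_{w\bi}\Ind_{\ut}N.
\end{equation}
Both functors are exact and preserve finitely generated projective modules.

A {\em word of $V$} is a word $\bi$ with $1_{\bi}V\neq0$. The {\em prefixes} and {\em suffixes} of $\bi$ are the elements $\al_{i_1}+\dots+\al_{i_s}$ and $\al_{i_{s+1}}+\dots+\al_{i_n}$ for $0\leq s\leq n$. The prefixes and suffixes of $V$ are those of its words.

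The next lemma is a form of the fact, due to \cite{TW}, that the edges of character polytopes are parallel to roots.

\begin{Lemma}\label{LRoots}
Let $V$ be an $R_\theta$-module and $\Sigma\subseteq\Phi_+$. If every root which is a prefix of $V$ lies in $\Sigma$, then every prefix of $V$ is a sum of roots from $\Sigma$. The same holds for suffixes.
\end{Lemma}
\begin{proof}
Let $\be$ be a prefix of $V$. Replacing $V$ by the non-zero $R_\be$-module $1_{\be,\theta-\be}V$, we may assume that $\be=\theta$. Let $\bar R$ be the quotient of $R_\theta$ by the idempotents $1_{\bi}$ which kill $V$. It is non-zero and has finitely generated components, so $\bar R\otimes_kk/\mm\neq0$ for some maximal ideal $\mm$. This algebra has a finite dimensional irreducible module $L$, and every word of $L$ is a word of $V$.

By the categorified Serre relations \cite{KL2,Ro}, the rule $e_{i_1}\cdots e_{i_n}\mapsto\dim1_{\bi}L$ defines a non-zero linear form on $U(\mathfrak n)_\theta$. By the PBW theorem, $U(\mathfrak n)_\theta$ is spanned by products of root vectors in which the roots outside $\Sigma$ come first. A product starting with a root vector for $\ga\notin\Sigma$ is a combination of monomials whose words have prefix $\ga$, so the form kills it. Hence some product involves only roots from $\Sigma$. For suffixes, put the roots outside $\Sigma$ last.
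\end{proof}

\subsection{Intertwiners}
In this subsection the ground ring is an algebraically closed field $E$, and modules are finite dimensional and {\em ungraded}. The {\em spectrum} of a module $M$ over $R_\theta$ or $R_{\ut}$ is the set of pairs $(i_r,a)\in I\times E$ such that $a$ is an eigenvalue of $y_r$ on $1_{\bi}M$, for some $\bi$ and $r$. Restriction does not enlarge the spectrum. Neither does induction, as one sees by filtering (\ref{EShuffle}) by the length of $w$. Call $M$ and $N$ {\em unlinked} if $Q_{ij}(a,b)\neq0$ whenever $i\neq j$, the pair $(i,a)$ is in the spectrum of $M$, and $(j,b)$ is in the spectrum of $N$.

\begin{Lemma}\label{LCommute}
If $M$ and $N$ are unlinked, then $M\circ N\cong N\circ M$.
\end{Lemma}
\begin{proof}
Put $\chi_r1_{\bi}:=(\psi_r(y_r-y_{r+1})+1)1_{\bi}$ if $i_r=i_{r+1}$, and $\chi_r1_{\bi}:=\psi_r1_{\bi}$ otherwise. By \cite[Lemma 1.3.1]{KKK}, the $\chi_r$ satisfy the braid relations, and
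$$\chi_r^21_{\bi}=(Q_{i_r,i_{r+1}}(y_r,y_{r+1})+\de_{i_r,i_{r+1}})1_{\bi},\qquad \chi_wy_r=y_{w(r)}\chi_w.$$
Moreover, $\chi_w\psi_r=\psi_{w(r)}\chi_w$ if $w(r+1)=w(r)+1$. So $u\otimes v\mapsto\chi_w(v\otimes u)$, with $w$ the transposition of the two blocks, defines a homomorphism $M\circ N\to N\circ M$. Compose it with the analogous map in the other direction. The result is induced from the endomorphism of $M\boxtimes N$ which acts on $1_{\bi}M\boxtimes1_{\bj}N$ by
$$\prod_{r,s:\ i_r\neq j_s}Q_{i_r,j_s}(y_r\otimes1,1\otimes y_s).$$
This operator is invertible by assumption. So our homomorphism is injective, and the two modules have the same dimension.
\end{proof}

\section{Semicuspidal algebras}\label{SSemi}

In \S\S\ref{SSComplex}--\ref{SST1} we fix a functional $\phi$ and $\theta\in Q_+$ of height $n\geq1$ with $\phi(\theta)\leq0$. We write $R:=R_\theta$ and $C:=C^\phi_\theta$. A word $\bi$ is {\em bad} if $B(\bi)\neq\varnothing$, and {\em good} otherwise. So $\bi$ is good exactly when $\phi\leq0$ on all of its prefixes.

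\subsection{The complex}\label{SSComplex}
For $S\subseteq\{1,\dots,n-1\}$, let $R_S\subseteq R$ be the subalgebra generated by all $1_{\bi}$, all $y_r$, and the $\psi_r$ with $r\notin S$. It is the direct sum of the parabolic subalgebras whose blocks are cut at the positions in $S$. The idempotent
$$e_S:=\sum_{\bi:\ S\subseteq B(\bi)}1_{\bi}$$
is central in $R_S$. Put
$$X_S:=Re_S\otimes_{R_S}e_SR.$$
For $s\in S$ we have $R_S\subseteq R_{S\setminus\{s\}}$ and $e_Se_{S\setminus\{s\}}=e_S$. So $a\otimes b\mapsto a\otimes b$ defines a bimodule map $\partial_s:X_S\to X_{S\setminus\{s\}}$, and these maps commute. Define the complex $X=X^\phi_\theta$ by
$$X_m:=\bigoplus_{|S|=m}X_S,\qquad d|_{X_S}:=\sum_{s\in S}(-1)^{|\{t\in S\mid t<s\}|}\partial_s.$$
It lives in degrees $0,\dots,n-1$. We have $X_0=R$ and $H_0(X)=R/\sum_sRe_{\{s\}}R=C$. The formation of $X$ commutes with base change. The map $a\otimes b\mapsto\tau(b)\otimes\tau(a)$ is an automorphism of $X$ which exchanges the two module structures.

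By the basis theorem, as a right module,
\begin{equation}\label{ETerms}
X_S\ \text{is a finite direct sum of shifts of modules $1_{\bi}R$ with $S\subseteq B(\bi)$},
\end{equation}
and similarly on the left. For $S\neq\varnothing$ and an $R$-module $M$, transitivity of induction shows that
\begin{equation}\label{EInduced}
X_S\otimes_RM\ \text{is a direct sum of modules $\Ind_{\be,\theta-\be}N$ with $\phi(\be)>0$}.
\end{equation}

\subsection{Descents}
Put $W(\bj):=\{w\in\Si_n\mid\Des(w)=B(w\bj)\}$.

\begin{Proposition}\label{PDescents}
The complex $X1_{\bj}$ of left $R$-modules is homotopy equivalent to a complex whose $m$th term is $\bigoplus q^{\deg\psi_w1_{\bj}}R1_{w\bj}$, summed over the $w\in W(\bj)$ with $|\Des(w)|=m$.
\end{Proposition}
\begin{proof}
A permutation $w$ is shortest in the coset $\langle s_r\mid r\notin S\rangle w$ if and only if $\Des(w)\subseteq S$. So $R1_{\bj}=\bigoplus_{\Des(w)\subseteq S}R_S\psi_w1_{\bj}$, each summand being a shift of $R_S1_{w\bj}$. Therefore
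$$X_S1_{\bj}=\bigoplus_{w:\ \Des(w)\subseteq S\subseteq B(w\bj)}[w,S],$$
where $[w,S]:=R1_{w\bj}\otimes\psi_w1_{\bj}\cong q^{\deg\psi_w1_{\bj}}R1_{w\bj}$.

Let $s\in S$ and $T:=S\setminus\{s\}$. If $s\notin\Des(w)$, then $\partial_s$ maps $[w,S]$ identically onto $[w,T]$. If $s\in\Des(w)$, then $w$ is not shortest in its coset for $T$. By the basis theorem and induction on length, $\psi_w1_{\bj}$ then lies in the sum of the $R_T\psi_v1_{\bj}$ with $\Des(v)\subseteq T$ and $\ell(v)<\ell(w)$. So in this case $\partial_s$ maps $[w,S]$ into the sum of the $[v,T]$ with $\ell(v)<\ell(w)$.

For each $w$ with $\Des(w)\subsetneq B(w\bj)$, choose $t_w\in B(w\bj)\setminus\Des(w)$. Taking only such $w$, let $U$ be the sum of the $[w,S]$ with $t_w\in S$, and $U'$ the sum of those with $t_w\notin S$. The component $U\to U'$ of $d$ is triangular with respect to length. Its diagonal entries are the isomorphisms $\pm\partial_{t_w}:[w,S]\to[w,S\setminus\{t_w\}]$, so it is an isomorphism. Hence $U\oplus dU$ is a contractible subcomplex. As a module, it has as a complement the sum of the remaining summands, namely the $[w,\Des(w)]$ with $w\in W(\bj)$. The quotient by $U\oplus dU$ is the required complex.
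\end{proof}

\begin{Lemma}\label{LEmpty}
If $\bj$ is bad, then $W(\bj)=\varnothing$.
\end{Lemma}
\begin{proof}
Suppose that $w\in W(\bj)$, and put $\si:=w^{-1}$. For $0\leq s\leq n$ let $p_s:=\sum_{t\leq s}\phi(\al_{j_{\si(t)}})$. Then $p_0=0$ and $p_n\leq0$. For $1\leq s<n$ we have $p_s>0$ if and only if $\si(s)>\si(s+1)$.

Fix $m$. Put $\epsilon_s:=1$ if $\si(s)\leq m$, and $\epsilon_s:=0$ otherwise. Summation by parts gives
$$\phi(\al_{j_1}+\dots+\al_{j_m})=\sum_{s=1}^n\epsilon_s(p_s-p_{s-1})=\epsilon_np_n+\sum_{s=1}^{n-1}(\epsilon_s-\epsilon_{s+1})p_s.$$
If $\epsilon_s>\epsilon_{s+1}$, then $\si(s)<\si(s+1)$, so $p_s\leq0$. If $\epsilon_s<\epsilon_{s+1}$, then $\si(s)>\si(s+1)$, so $p_s>0$. Thus every term on the right is $\leq0$. As $m$ is arbitrary, $\bj$ is good.
\end{proof}

\begin{Corollary}\label{CKill}
The following hold for graded as well as ungraded modules.
\begin{enumerate}
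\item[(i)] For any $R$-module $M$, all words of the homology of $X\otimes_RM$ are good.
\item[(ii)] If $\phi(\be)>0$, then $X\otimes_R\Ind_{\be,\theta-\be}N$ is exact for any $R_{\be,\theta-\be}$-module $N$.
\item[(iii)] Let $Y$ be a bounded complex of $R$-modules whose homology has only good words. Then $Y=X_0\otimes_RY\to X\otimes_RY$ is a quasi-isomorphism.
\end{enumerate}
\end{Corollary}
\begin{proof}
Let $\bi$ be bad. By Proposition~\ref{PDescents} and Lemma~\ref{LEmpty}, $X1_{\bi}$ is a contractible complex of left modules. Applying $\tau$, we see that $1_{\bi}X$ is a contractible complex of right modules. This gives (i).

In (ii), the idempotent $1_{\be,\theta-\be}$ involves only bad words. So $X1_{\be,\theta-\be}$ is a bounded exact complex of projective right $R_{\be,\theta-\be}$-modules. It stays exact after tensoring with $N$.

In (iii), the complex $X_S\otimes_RY$ is exact for every $S\neq\varnothing$, by (\ref{ETerms}).
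\end{proof}

\subsection{Products of unlinked modules}
The next result bounds the homology of the fibers of $X$.

\begin{Proposition}\label{PFiber}
Let the ground ring be an algebraically closed field, and let $\theta=\theta_1+\dots+\theta_g$ with all $\theta_t\neq0$. Let $M_t$ be pairwise unlinked, finite dimensional, ungraded $R_{\theta_t}$-modules, and put $M:=M_1\circ\dots\circ M_g$. Then
$$H_m(X\otimes_RM)=0\qquad(m>n-g).$$
If $\phi(\theta_t)>0$ for some $t$, then $X\otimes_RM$ is exact.
\end{Proposition}
\begin{proof}
If $\phi(\theta_t)>0$, move $M_t$ to the front by Lemma~\ref{LCommute}, and apply Corollary~\ref{CKill}(ii).

Now suppose that $\phi(\theta_t)\leq0$ for all $t$. Then the complexes $Y^t:=X^\phi_{\theta_t}\otimes_{R_{\theta_t}}M_t$ are defined. Let $Y$ be the total complex of $Y^1\circ\dots\circ Y^g$. It vanishes above degree $\sum_t(\height\theta_t-1)=n-g$, and its degree zero term is $M$. We show that
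$$Y\longrightarrow X\otimes_RY\longleftarrow X\otimes_RM$$
are both quasi-isomorphisms, which proves the proposition.

By the K\"unneth formula and exactness of induction, the total homology of $Y$ is $H(Y^1)\circ\dots\circ H(Y^g)$. By Corollary~\ref{CKill}(i) and (\ref{EShuffle}), its words are shuffles of good words. A prefix of such a shuffle is a sum of prefixes of good words, so the shuffle is good. Corollary~\ref{CKill}(iii) now shows that the first map is a quasi-isomorphism.

A term of $Y$ of positive degree is a direct sum of modules $N_1\circ\dots\circ N_g$. Here each $N_t$ is a term of $Y^t$, and some $N_u$ has positive degree. The spectrum of $N_t$ is contained in that of $M_t$, so Lemma~\ref{LCommute} lets us move $N_u$ to the front. By (\ref{EInduced}) for $\theta_u$ and transitivity of induction, the product is then a direct sum of modules $\Ind_{\be,\theta-\be}N$ with $\phi(\be)>0$. So $X\otimes_R-$ sends every term of $Y/M$ to an exact complex, by Corollary~\ref{CKill}(ii). Hence $X\otimes_R(Y/M)$ is exact. Since the terms of $X$ are flat, the second map is a quasi-isomorphism.
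\end{proof}

\subsection{Proof of Theorem~\ref{T1}}\label{SST1}
First let $k$ be a field. Fix $\bj\in I^\theta$, and put $A:=k[y_1,\dots,y_n]$. By (\ref{ETerms}) and the basis theorem, right multiplication makes $X1_{\bj}$ a complex of finitely generated free $A$-modules. We check the hypothesis of Lemma~\ref{LAcyc}.

Let $\pp\subset A$ be a prime, let $E$ be an algebraic closure of $\kappa(\pp)$, and let $a_r\in E$ be the image of $y_r$. Let $L_r$ be the one-dimensional module over $R_{\al_{j_r}}\otimes_kE=E[y]$ on which $y$ acts as $a_r$. Then
\begin{equation}\label{EFiber}
X1_{\bj}\otimes_AE\cong X_E\otimes_{R_E}(L_1\circ\dots\circ L_n),
\end{equation}
where the subscript $E$ denotes extension of scalars from $k$.

Form a graph on $\{1,\dots,n\}$ by joining $r$ and $s$ when $j_r\neq j_s$ and $Q_{j_r,j_s}(a_r,a_s)=0$. Let $G_1,\dots,G_g$ be its connected components. If $r$ and $s$ lie in different components, then $L_r$ and $L_s$ are unlinked. So Lemma~\ref{LCommute} gives
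$$L_1\circ\dots\circ L_n\cong M_1\circ\dots\circ M_g,$$
where $M_t$ is the product of the $L_r$ with $r\in G_t$. The $M_t$ are pairwise unlinked. By Proposition~\ref{PFiber}, the complex (\ref{EFiber}) has no homology above degree $n-g$.

If $r$ and $s$ are joined, then $a_r$ is algebraic over $k(a_s)$, because $Q_{j_r,j_s}$ has invertible leading coefficient in each variable. So each component contributes at most one to the transcendence degree of $\kappa(\pp)$ over $k$, and
\begin{equation}\label{EDim}
\dim A/\pp\leq g.
\end{equation}
Hence $\height\pp\geq n-g$. Lemma~\ref{LAcyc} applies, and $H_m(X)=0$ for $m>0$.

Now let $k$ be any commutative ring. Each graded component of $1_{\bi}X1_{\bj}$ is a bounded complex of finitely generated free $k$-modules. By the case of a field, it satisfies the hypothesis of Lemma~\ref{LSplit}. Therefore
\begin{equation}\label{EHtpy}
X\to C\ \text{is a homotopy equivalence of complexes of $k$-modules},
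\end{equation}
and the components of $1_{\bi}C1_{\bj}$ are finitely generated projective. With (\ref{ETerms}) this proves (i). Part (ii) follows from (i) and Proposition~\ref{PDescents}. Taking Euler characteristics in (ii) gives
\begin{equation}\label{ERank}
\dim_q1_{\bi}C1_{\bj}=\sum_{w\in W(\bj)}(-1)^{|\Des(w)|}\,q^{\deg\psi_w1_{\bj}}\dim_q1_{\bi}R1_{w\bj}.
\end{equation}
By the basis theorem, the right hand side depends neither on $k$ nor on the parameters. This proves (iii). \qed

\begin{Example}
Let $I=\{1,2\}$, $(\al_i,\al_i)=2$ and $(\al_1,\al_2)=-m<0$. Take $\theta=\al_1+2\al_2$, $\phi(\al_1)=-2$ and $\phi(\al_2)=1$. The only good word is $122$, and the resolution is
$$0\to q^{2m-2}R1_{221}\to(q^m+q^{m-2})R1_{212}\to R1_{122}\to C\to0.$$
Hence $\dim_qC=(1+q^{-2})(1-q^{2m})(1-q^{2m-2})/(1-q^2)^3$. For $m=1$ we have $C=0$, and the sequence is the categorified Serre relation. The root $\theta$ is real for $m=2$ and imaginary for $m\geq3$.
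\end{Example}

\subsection{Semicuspidal modules}
Fix a convex preorder. Let $\theta$ be a sum of roots from an equivalence class $\cc$. As in \cite{KM}, an $R_\theta$-module is {\em semicuspidal} if its prefixes are sums of roots $\preceq\cc$ and its suffixes are sums of roots $\succeq\cc$. The {\em semicuspidal algebra} $C_\theta$ is the quotient of $R_\theta$ by the idempotents $1_{\bi}$ which kill all semicuspidal modules. We put $C_0:=R_0=k$.

\begin{Lemma}\label{LSemi}
Let $\phi$ be adapted to $\cc$ on $\Gamma_\theta$. An $R_\theta$-module is semicuspidal if and only if $\phi\leq0$ on its prefixes. In particular, $C_\theta=C^\phi_\theta$.
\end{Lemma}
\begin{proof}
The condition is clearly necessary. Suppose that it holds. Since $\phi(\theta)=0$, we also have $\phi\geq0$ on the suffixes. So roots which are prefixes are $\preceq\cc$, and roots which are suffixes are $\succeq\cc$. Now apply Lemma~\ref{LRoots}.
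\end{proof}

In affine $ADE$ types, the growth bound implied by the next result is \cite[Theorem 15.5]{McNAff}; see also \cite[\S6.4]{KM}. The result is not needed in Section~\ref{SStratKLR}.

\begin{Proposition}\label{PBounded}
Let $k$ be a field. Let $\al$ be a positive root which is indivisible in $Q$, and whose equivalence class consists of multiples of $\al$. Then $C_\al$ is free of finite rank over $k[z]$ for some homogeneous central element $z\in R_\al$ of positive degree. Every non-zero finitely generated projective $C_\al$-module has projective dimension exactly $\height(\al)-1$ over $R_\al$.
\end{Proposition}
\begin{proof}
Let $n=\height(\al)$. After a small perturbation we may assume that the adapted functional $\phi$ is non-zero on every $\be\neq0,\al$ with $\be,\al-\be\in Q_+$. Use the notation of \S\ref{SST1}, and let $\pp$ lie in the support of the $A$-module $C_\al1_{\bj}$. Then the complex (\ref{EFiber}) has non-zero $H_0$. By Proposition~\ref{PFiber}, $\phi\leq0$ on the weight of each $M_t$. These weights add up to $\al$, so $\phi$ vanishes on all of them, and $g=1$. By (\ref{EDim}), $C_\al$ has Krull dimension at most $1$ as a module over the center $\Lambda$ of $R_\al$.

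Theorem~\ref{T1} gives a free $\Lambda$-resolution of $C_\al$ of length at most $n-1$. By the Auslander--Buchsbaum formula, every non-zero finitely generated projective $C_\al$-module is therefore Cohen--Macaulay of dimension $1$ over $\Lambda$, and has projective dimension $n-1$ over $\Lambda$. Take for $z$ a homogeneous parameter for the $\Lambda$-module $C_\al$. Since $R_\al$ is free over $\Lambda$, the projective dimension over $R_\al$ is at least $n-1$. It is at most $n-1$ by Theorem~\ref{T1}.
\end{proof}

\section{Stratifying KLR algebras}\label{SStratKLR}

Fix a convex preorder and $\theta\in Q_+$, and use the notation of \S\ref{SSKostant}. Write $R:=R_\theta$ and $\Xi:=\Xi(\theta)$. For $\xi\in\Xi$, put $C_\xi:=C_{\xi_1}\otimes\dots\otimes C_{\xi_h}$. An $R_\xi$-module is called semicuspidal if it factors through $C_\xi$. Until \S\ref{SST3}, $k$ is any commutative ring, and modules need not be finitely generated.

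\subsection{Cuspidal decompositions}
The next two lemmas adapt the arguments of \cite{McN,Kcusp,TW} to arbitrary modules.

\begin{Lemma}\label{LTri}
Let $N$ be a semicuspidal $R_\xi$-module. If $\Res_\zeta\Ind_\xi N\neq0$ for some $\zeta\in\Xi$, then $\zeta\leq\xi$. Moreover, the natural map $N\to\Res_\xi\Ind_\xi N$ is an isomorphism.
\end{Lemma}
\begin{proof}
In (\ref{EShuffle}), consider a word $\bi$ of $N$ and a shuffle $w$ with $1_\zeta1_{w\bi}\neq0$. Let $\kappa^a_b\in Q_+$ be the total weight of the letters which $w$ moves from block $a$ of $\xi$ to block $b$ of $\zeta$. Then block $a$ of $\bi$ consists of consecutive pieces of weights $\kappa^a_1,\dots,\kappa^a_h$, and $\zeta_b=\sum_a\kappa^a_b$.

Suppose that $\kappa^a_b=0$ whenever $a\neq b$ and $\min(a,b)<t$; this is vacuous for $t=1$. Then $\zeta_t=\sum_{a\geq t}\kappa^a_t$. For $a\geq t$, the element $\kappa^a_t$ is a prefix of block $a$, hence a sum of roots $\preceq\cc_a$. So $\phi_t(\kappa^a_t)\leq0$, with strict inequality if $a>t$ and $\kappa^a_t\neq0$. Since $\phi_t(\zeta_t)=0$, we get $\kappa^a_t=0$ for $a>t$. Thus $\xi_t-\zeta_t=\sum_{b>t}\kappa^t_b\in Q_+$. If $\xi_t=\zeta_t$, our assumption therefore holds for $t+1$.

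It follows that $\xi_t-\zeta_t\in Q_+$ at the first index where $\xi$ and $\zeta$ differ. The same argument with suffixes treats the last such index. If $\xi=\zeta$, then $\kappa^a_b=0$ for all $a\neq b$, so $w=1$.
\end{proof}

\begin{Lemma}\label{LHN}
For every non-zero $R$-module $M$ there is $\xi\in\Xi$ such that $\Res_\xi M$ is non-zero and semicuspidal.
\end{Lemma}
\begin{proof}
We choose $\xi_1,\xi_2,\dots$ in turn. Put $\eta_a:=\theta-\xi_1-\dots-\xi_{a-1}$, and regard $V_a:=1_{\xi_1,\dots,\xi_{a-1},\eta_a}M$ as an $R_{\eta_a}$-module. Assume that $V_a\neq0$ and that its prefixes are sums of roots from $\cc_a\cup\dots\cup\cc_h$. This holds for $a=1$.

Then $\phi_a\leq0$ on the prefixes of $V_a$. Among the prefixes on which $\phi_a$ vanishes, choose $\xi_a$ of maximal height; possibly $\xi_a=0$. It is a sum of roots from $\cc_a$. The module $V_{a+1}$ is non-zero, and it is semicuspidal over $R_{\xi_a}$ by Lemma~\ref{LSemi}. If $\ga\neq0$ is a prefix of the $R_{\eta_{a+1}}$-module $V_{a+1}$, then $\xi_a+\ga$ is a prefix of $V_a$. By maximality, $\phi_a(\ga)<0$. Lemma~\ref{LRoots} now shows that our assumption holds for $a+1$.

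At the end $\eta_{h+1}$ is an empty sum of roots. So $\xi\in\Xi$, and $V_{h+1}=\Res_\xi M$ has the required properties.
\end{proof}

\subsection{Standard filtrations}
Define the $(C_\xi,R)$-bimodule
$$D_\xi:=C_\xi\otimes_{R_\xi}1_\xi R.$$
Since $1_\xi R$ is projective on both sides, for every $R$-module $M$ we have
\begin{equation}\label{ETor}
\Tor^R_m(D_\xi,M)\cong\Tor^{R_\xi}_m(C_\xi,\Res_\xi M).
\end{equation}
Twisting by $\tau$ turns $D_\xi$ into $\Ind_\xi C_\xi$, so Lemma~\ref{LTri} gives
\begin{equation}\label{ERightTri}
D_\xi1_\zeta\neq0\ \Longrightarrow\ \zeta\leq\xi.
\end{equation}

Let $X_\xi$ be the tensor product over $k$ of the complexes $X^{\phi_a}_{\xi_a}$ with $\xi_a\neq0$. By Lemma~\ref{LSemi} and (\ref{EHtpy}), it is a resolution of $C_\xi$. It has length at most $\height(\theta)-l(\xi)$, and its terms are projective over $R_\xi$ on each side.

\begin{Proposition}\label{PTor}
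Let $N$ be a semicuspidal $R_\zeta$-module. Then $\Tor^R_m(D_\xi,\Ind_\zeta N)$ is isomorphic to $N$ if $\xi=\zeta$ and $m=0$, and is zero otherwise.
\end{Proposition}
\begin{proof}
By (\ref{ETor}) and Lemma~\ref{LTri}, the group vanishes unless $\xi\leq\zeta$. It is also isomorphic to $\Tor^{R_\zeta}_m(D_\xi1_\zeta,N)$, so by (\ref{ERightTri}) it vanishes unless $\zeta\leq\xi$. For $\xi=\zeta$ it equals $\Tor^{R_\xi}_m(C_\xi,N)=H_m(X_\xi\otimes_{R_\xi}N)$. By (\ref{ETerms}), the terms of $X_\xi$ of positive degree are sums of shifts of modules $1_{\bi}R_\xi$ in which some block of $\bi$ is bad. Such $1_{\bi}$ kill $N$. So $X_\xi\otimes_{R_\xi}N$ is just $N$ in degree zero.
\end{proof}

Part (i) of the next result is a version of the usual homological criterion for standard filtrations; compare \cite[Theorem 3.13]{BKM}.

\begin{Proposition}\label{PFilt}
Let $M$ be an $R$-module with $\Tor^R_1(D_\zeta,M)=0$ for all $\zeta\in\Xi$. Put $N_\xi:=D_\xi\otimes_RM$.
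\begin{enumerate}
\item[(i)] $M$ has a filtration with subquotients $\Ind_\xi N_\xi$, one for each $\xi\in\Xi$.
\item[(ii)] If $\Om\subseteq\Xi$ is upper, then $J_\Om M$ is filtered by the $\Ind_\xi N_\xi$ with $\xi\in\Om$, and $M/J_\Om M$ is filtered by those with $\xi\notin\Om$.
\end{enumerate}
\end{Proposition}
\begin{proof}
(i) It suffices to find a filtration by modules induced from semicuspidal $R_\xi$-modules, with each $\xi$ used at most once. Indeed, Proposition~\ref{PTor} then identifies these semicuspidal modules with the $N_\xi$. We use induction on the number of $\xi$ with $\Res_\xi M\neq0$. If there are none, then $M=0$ by Lemma~\ref{LHN}.

Otherwise choose $\xi$ as in Lemma~\ref{LHN}, and put $N:=\Res_\xi M$. Let $Z$, $U$ and $M'$ be the kernel, image and cokernel of the natural map $\Ind_\xi N\to M$. By Lemma~\ref{LTri}, $\Res_\xi Z=0$ and $\Res_\xi M'=0$. So $\Tor^R_1(D_\xi,M')=0$ by (\ref{ETor}). For $\zeta\neq\xi$, the module $D_\zeta\otimes_RU$ is a quotient of $D_\zeta\otimes_R\Ind_\xi N=0$. The exact sequence
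$$\Tor_1^R(D_\zeta,M)\to\Tor^R_1(D_\zeta,M')\to D_\zeta\otimes_RU$$
then gives $\Tor_1^R(D_\zeta,M')=0$ as well. By induction $M'$ has a filtration of the required kind, and $\xi$ does not occur in it. It remains to show that $Z=0$.

Proposition~\ref{PTor} gives $\Tor_2^R(D_\zeta,M')=0$ for all $\zeta$, whence $\Tor_1^R(D_\zeta,U)=0$. So $D_\zeta\otimes_RZ$ embeds in $D_\zeta\otimes_R\Ind_\xi N$, which is zero for $\zeta\neq\xi$. Also $D_\xi\otimes_RZ=0$, since $\Res_\xi Z=0$. But if $Z\neq0$, Lemma~\ref{LHN} provides $\zeta$ with $D_\zeta\otimes_RZ\cong\Res_\zeta Z\neq0$. Hence $Z=0$.

(ii) Let $\xi\in\Om$ and $\zeta\notin\Om$. Then $\xi\not\leq\zeta$, so $\Res_\xi\Ind_\zeta N_\zeta=0$. Writing $\ext$ for extensions of graded modules, we get
$$\ext^1_R(\Ind_\xi N_\xi,\Ind_\zeta N_\zeta)\cong\ext^1_{R_\xi}(N_\xi,\Res_\xi\Ind_\zeta N_\zeta)=0.$$
We can therefore rearrange the filtration so that the subquotients with $\xi\in\Om$ filter a submodule $M_\Om$. This submodule is generated by its subspaces $1_\xi M_\Om$ with $\xi\in\Om$, and these $1_\xi$ kill $M/M_\Om$. So $M_\Om=J_\Om M$.
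\end{proof}

\subsection{Proof of Theorem~\ref{T2}}
Lemma~\ref{LHN}, applied to $R/J_\Xi$, shows that $J_\Xi=R$. Let $\xi$ be minimal in an upper set $\Om$. Then $\Om':=\Om\setminus\{\xi\}$ is also upper. Put $J:=J_\Om$ and $J':=J_{\Om'}$.

By Proposition~\ref{PFilt} for $M=R$, the left module $J$ is filtered by the $\Ind_\zeta D_\zeta$ with $\zeta\in\Om$. By Proposition~\ref{PTor}, we may apply Proposition~\ref{PFilt} again, to $M=J$ and $\Om'$. Since $J'$ is generated by idempotents, $J'J=J'$. We conclude that $J/J'$ is induced from a semicuspidal $R_\xi$-module. By Lemma~\ref{LTri}, this module is $1_\xi(J/J')=1_\xi R/1_\xi J'$, and multiplication gives an isomorphism
$$R1_\xi\otimes_{R_\xi}(1_\xi R/1_\xi J')\stackrel{\sim}{\longrightarrow}J/J'.$$
As $1_\xi R/1_\xi J'$ is semicuspidal, the surjection from $1_\xi R$ onto it factors through $D_\xi$. Conversely, no $\zeta\in\Om'$ satisfies $\zeta\leq\xi$, so $D_\xi J'=0$ by (\ref{ERightTri}). Hence $1_\xi R/1_\xi J'=D_\xi$, as required. \qed

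\subsection{Proof of Theorem~\ref{T3}}\label{SST3}
Now let $k$ be a field. For $\xi\in\Xi$, let $\{L_\pi\mid\pi\in\Pi_\xi\}$ be the irreducible $C_\xi$-modules up to isomorphism and shift. Let $\De_\pi$ be the projective cover of $L_\pi$ over $C_\xi$. Put $\Pi:=\bigsqcup_\xi\Pi_\xi$, and define $\rho(\pi):=\xi$ for $\pi\in\Pi_\xi$. In affine $ADE$ types, $\Pi$ is the set of root partitions, and the modules below are those of \cite[\S6.2]{KM}.

\smallskip
{\em Irreducible modules.} We first recover the classification of \cite{TW}. Let $\pi\in\Pi_\xi$. The module $\Ind_\xi\De_\pi$ is generated by $1_\xi\Ind_\xi\De_\pi=\De_\pi$. So a submodule $U$ is proper exactly when $1_\xi U\subseteq\rad\De_\pi$. It follows that $\Ind_\xi\De_\pi$ has an irreducible head $L(\pi)$, which is also the head of its quotient $\Ind_\xi L_\pi$. By Lemma~\ref{LTri},
\begin{equation}\label{ESimple}
\Res_\xi L(\pi)\cong L_\pi,\qquad\text{and}\qquad\Res_\zeta L(\pi)\neq0\ \Longrightarrow\ \zeta\leq\xi.
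\end{equation}
So $L(\pi)$ determines $\pi$. By Lemma~\ref{LHN} and adjunction, every irreducible $R$-module is a quotient of a shift of some $\Ind_\xi L_\pi$. Thus the $L(\pi)$, $\pi\in\Pi$, are all the irreducible $R$-modules up to shift.

\smallskip
{\em Standard modules and {\tt (Filt)}.} Apply Proposition~\ref{PFilt} to $M=P(\pi)$. Each $N_\zeta=C_\zeta\otimes_{R_\zeta}\Res_\zeta P(\pi)$ is a finitely generated projective $C_\zeta$-module. So $\Ind_\zeta N_\zeta$ is a finite direct sum of shifts of modules $\Ind_\zeta\De_\si$ with $\si\in\Pi_\zeta$.

Let $\zeta$ be minimal subject to $N_\zeta\neq0$, and put $\Om:=\{\eta\in\Xi\mid\eta\not\leq\zeta\}$. By Proposition~\ref{PFilt}(ii), $P(\pi)/J_\Om P(\pi)\cong\Ind_\zeta N_\zeta$. This module has head $L(\pi)$, which forces $\zeta=\xi$ and $N_\xi\cong\De_\pi$. Consequently every other $\eta$ with $N_\eta\neq0$ satisfies $\eta>\xi$.

By (\ref{ESimple}), a module is killed by $J_\Om$ if and only if all its composition factors $L(\si)$ satisfy $\si\leq\pi$. Therefore
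$$K(\pi)=J_\Om P(\pi),\qquad\De(\pi)\cong\Ind_\xi\De_\pi,$$
and Proposition~\ref{PFilt}(ii) gives {\tt (Filt)}.

Again by (\ref{ESimple}), a subquotient of $\De(\pi)$ has only composition factors $L(\si)$ with $\si<\pi$ if and only if $1_\xi$ kills it. So $\bar\De(\pi)$ is the quotient of $\De(\pi)$ by the submodule generated by $1_\xi\rad\De(\pi)=\rad\De_\pi$. That is, $\bar\De(\pi)\cong\Ind_\xi L_\pi$.

\smallskip
{\em The condition {\tt (Flat)}.} Here we follow \cite[\S6.3]{KM}. The module $\De_\xi:=\bigoplus_{\pi\in\Pi_\xi}\De_\pi$ is a projective generator for $C_\xi$. By adjunction and Lemma~\ref{LTri}, $B_\xi\cong\End_{C_\xi}(\De_\xi)^{\rm op}$. So $B_\xi$ is Morita equivalent to $C_\xi$, and $\De_\xi$ is finitely generated projective over $B_\xi$. By (\ref{EShuffle}), the $B_\xi$-module $\De(\xi)=\Ind_\xi\De_\xi$ is a finite direct sum of copies of $\De_\xi$, if gradings are ignored. So it is finitely generated projective too.

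\smallskip
Finally, $\De_\pi$ is a summand of a shift of $C_\xi$. Inducing the resolution $X_\xi$ gives the bound on the projective dimension of $\De(\pi)$. \qed

\section{Reduction modulo $p$}\label{SRed}

We now indicate the ground ring by a subscript, and fix a convex preorder.

\begin{Corollary}\label{CFree}
Let $\theta$ be a sum of roots from one equivalence class. Let $\OO$ be a principal ideal domain containing the coefficients of the parameters, with the leading coefficients being units. Then $C_{\theta,\OO}$ is free over $\OO$, and $C_{\theta,k}\cong C_{\theta,\OO}\otimes_\OO k$ for every commutative $\OO$-algebra $k$.
\end{Corollary}
\begin{proof}
By Lemma~\ref{LSemi}, both algebras are quotients by the same set of idempotents, namely those of the bad words. This gives the isomorphism. Freeness follows from Theorem~\ref{T1}(iii).
\end{proof}

By (\ref{ERank}), the set of words $\bi$ with $1_{\bi}=0$ in $C_\theta$ is the same over all non-zero ground rings. So it does not matter over which field the non-semicuspidal words are determined. For affine $ADE$ types, $\theta=n\de$ and $\OO=\Z_p$, Corollary~\ref{CFree} is the conjecture of \cite[\S7.2]{KM}.

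Now let $\OO$ be a complete discrete valuation ring, with fraction field $K$ and residue field $F$, and let the parameters be defined over $\OO$. Fix $\xi\in\Xi(\theta)$. For $\si\in\Pi_{\xi,K}$, choose a graded $R_{\xi,\OO}$-stable lattice $L_{\si,\OO}$ in $L_{\si,K}$. For $\pi\in\Pi_{\xi,F}$, put
$$d_{\si,\pi}(q):=[L_{\si,\OO}\otimes_\OO F:L_{\pi,F}]_q.$$

\begin{Corollary}\label{CLift}
For every $\pi\in\Pi_{\xi,F}$ there is an $\OO$-free $R_{\theta,\OO}$-module $\De(\pi)_\OO$ with
$$\De(\pi)_\OO\otimes_\OO F\cong\De(\pi)_F,\qquad\De(\pi)_\OO\otimes_\OO K\cong\bigoplus_{\si\in\Pi_{\xi,K}}d_{\si,\pi}(q^{-1})\,\De(\si)_K.$$
\end{Corollary}
\begin{proof}
Write $\De_{\pi,F}\cong q^dC_{\xi,F}\,\bar\epsilon$ for an idempotent $\bar\epsilon$ of degree zero. The degree zero part of $C_{\xi,\OO}$ is finite over $\OO$, so $\bar\epsilon$ lifts to an idempotent $\epsilon$. The module $\De_{\pi,\OO}:=q^dC_{\xi,\OO}\,\epsilon$ is $\OO$-free by Corollary~\ref{CFree}, and it reduces to $\De_{\pi,F}$. Moreover, $\De_{\pi,\OO}\otimes_\OO K$ is projective over $C_{\xi,K}$, and
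$$\dim_q\Hom(\De_{\pi,\OO}\otimes_\OO K,L_{\si,K})=q^{-d}\dim_q\epsilon L_{\si,\OO}=d_{\si,\pi}(q).$$
So $\De_{\si,K}$ occurs in it with multiplicity $d_{\si,\pi}(q^{-1})$. Put $\De(\pi)_\OO:=\Ind_\xi\De_{\pi,\OO}$, and note that induction commutes with base change.
\end{proof}

In the setting of \cite{KM}, the $d_{\si,\pi}$ are products of decomposition numbers of classical Schur algebras \cite[\S7.1]{KM}. They form the identity matrix when $p>\min_in_i$. In that range Corollary~\ref{CLift} says that $\De(\pi)_F$ is a reduction of $\De(\pi)_K$, as in \cite[Theorem 3]{KM}. For the remaining primes it gives the form which that statement takes.

\end{document}
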